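# The Julia–Wolff–Carathéodory theorem for the full Schur class of the polydisk, and the exact range of the Hilbert space formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first-order behaviour of any holomorphic $f:\Delta^n\to\Delta$ throughout the Korányi regions at any boundary point $x$ satisfying Julia's condition, and we characterize the directional derivatives that occur. A Hilbert space formula for these derivatives was known for Schur–Agler functions. We prove that it holds for all $f$ if and only if $x$ has at most three unimodular coordinates. In particular it holds on the tridisk, although von Neumann's inequality fails there. The proof also settles the Bessmertnyĭ realization problem, in the form studied by Kalyuzhnyĭ-Verbovetzkiĭ, in every dimension.

## 1. Introduction

Let $\Delta$ be the unit disk, $\mathbb T$ the unit circle, $\Pi$ the right half-plane and $\mathbb H$ the upper half-plane. On $\mathbb C^n$ we use the sup norm. Products and quotients of vectors are coordinatewise, and $\mathbf 1=(1,\dots,1)$.

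Fix $x\in\partial\Delta^n$, with coordinates ordered so that $|x_j|=1$ exactly for $j\le d$. Write $z=(z',z'')\in\Delta^d\times\Delta^{n-d}$ and put
$$\delta=1-\|z\|,\qquad w_j=1-\bar x_jz_j,\qquad \rho_j=\frac{|x_j-z_j|^2}{1-|z_j|^2}\qquad(j\le d).$$
The Korányi regions at $x$ are
$$H(x,M)=\Big\{z\in\Delta^n:\ \frac{1+\|z\|}{1-\|z\|}\max_{j\le d}\rho_j<M^2\Big\},\qquad M>1.$$
Let $f:\Delta^n\to\Delta$ be holomorphic and satisfy Julia's condition
$$\alpha:=\liminf_{z\to x}\frac{1-|f(z)|}{1-\|z\|}<\infty .\tag{1}$$
Abate's Julia lemma [Ab, Theorem 3.1 and Remark 3.1] says that $\alpha>0$ and that for some $\tau\in\mathbb T$
$$\frac{|\tau-f(z)|^2}{1-|f(z)|^2}\le\alpha\max_{j\le d}\rho_j\qquad(z\in\Delta^n).\tag{2}$$

### Previous results

Abate's main theorem [Ab, Theorem 4.1] gives limits of the incremental ratios and first derivatives of $f$ along *special restricted* curves. On such curves $w_j/w_k\to1$, so they see only the diagonal direction. On a whole Korányi region he proves boundedness, with $|df_z(v)|\le C\alpha M^6\|v\|$ [Ab, Remark 4.4].

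For $n=2$, Agler, McCarthy and Young [AMY1] proved that all inward directional derivatives exist. Agler, Tully-Doyle and Young [ATY] characterized these derivatives, and McCarthy and Pascoe [MP] studied when they are linear.

For $n\ge3$, the best result I know is due to Agler, Evans, Lykova and Young [AELY]. It concerns *Schur–Agler* functions, those with $\|f(T)\|\le1$ for all commuting $n$-tuples $T$ of strict contractions. For $n\ge3$ this is a proper restriction [Va]. They prove the following. If $f$ is Schur–Agler, $d=n$ and (1) holds, then $h(v)=\lim_{s\downarrow0}\big(1-\bar\tau f(x(\mathbf 1-sv))\big)/s$ exists for $v\in\Pi^d$, and
$$h(v)=V^*\Big(\frac{Y_1}{v_1}+\dots+\frac{Y_d}{v_d}\Big)^{-1}V,\qquad Y_j\ge0,\quad \sum_jY_j=I.\tag{3}$$
Here the $Y_j$ act on an auxiliary Hilbert space, and $V$ is a bounded operator from $\mathbb C$ into that space.

The theorem of Arosio and Fiacchi [AF] for convex domains of finite type does not cover polydisks.

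### New results

Let $\mathcal P_d$ be the set of holomorphic $h:\Pi^d\to\Pi$ with $h(tv)=th(v)$ for all $t>0$.

**Theorem 1.** *Let $f:\Delta^n\to\Delta$ be holomorphic and satisfy (1).*

**(a)** *There is $h\in\mathcal P_d$, the* slope function *of $f$ at $x$, such that $h(\mathbf 1)=\alpha$ and*
$$\lim_{s\downarrow0}\frac{\tau-f(x'(\mathbf 1-sv),z'')}{s}=\tau h(v)$$
*locally uniformly in $(v,z'')\in\Pi^d\times\Delta^{n-d}$.*

**(b)** *Put $R(z)=f(z)-\tau(1-h(w))$. For every multi-index $\gamma=(\gamma',\gamma'')$ and every $M>1$,*
$$\partial^\gamma R(z)=o(\delta^{1-|\gamma'|})\qquad\text{as }z\to x\text{ in }H(x,M).$$
*In particular, $\partial_jf(z)=\tau\bar x_j(\partial_jh)(w)+o(1)$ for $j\le d$, and $\partial_jf(z)=o(\delta)$ for $j>d$.*

**(c)** *On all of $\Delta^n$,*
$$\frac{|\tau-f(z)|^2}{1-|f(z)|^2}\le h(\rho_1,\dots,\rho_d)\le\alpha\max_j\rho_j .$$
*Among positively homogeneous functions of degree one on $(0,\infty)^d$, $h$ is the least that satisfies the first inequality.*

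**(d)** *On $H(x,M)$ we have $\sum_j|\partial_jf|\le4\alpha M^2$. The exponent $2$ is optimal if $d\ge2$.*

**(e)** *The following are equivalent: $\nabla f$ has a limit at $x$ within every Korányi region; $h$ is linear; $(1-t)\sum_{j\le d}x_j^2\,\partial_j^2f(tx)\to0$ as $t\uparrow1$.*

**(f)** *Every $h\in\mathcal P_d$ is a slope function, namely that of*
$$f_h(z)=\tau\,\frac{1-h(c)}{1+h(c)},\qquad c_j=\frac{x_j-z_j}{x_j+z_j}\quad(j\le d).$$

This contains Abate's theorem. By [Ab, Propositions 1.1 and 1.5], a special restricted curve eventually lies in a Korányi region and satisfies $w_j/w_k\to1$. So (b) and homogeneity give all of Abate's limits, and they identify the limit of $\partial_jf$, for $j\le d$, as $\tau\bar x_j\partial_jh(\mathbf 1)$.

Theorem 1 needs no Schur–Agler hypothesis, and its proof is an elementary normal families argument. The main result determines when that hypothesis can also be removed from formula (3).

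**Theorem 2.** *Let $n\ge d$ be arbitrary.*

**(a)** *If $d\le3$, the slope function of every $f$ satisfying (1) has the form (3). Moreover, there is a Schur–Agler function $f^\sharp$ with $f-f^\sharp=o(\delta)$ as $z\to x$ in every Korányi region.*

**(b)** *If $d\ge4$, there is a rational inner function satisfying (1) for which both conclusions of (a) fail.*

For a Hilbert space $\mathcal U$, let $\mathcal P_d(\mathcal U)$ be the set of holomorphic $h:\Pi^d\to L(\mathcal U)$ with $\operatorname{Re}h\ge0$ and $h(tv)=th(v)$ for $t>0$. The *Bessmertnyĭ class* $\mathcal B_d(\mathcal U)\subset\mathcal P_d(\mathcal U)$ consists of the Schur complements of pencils $\sum v_jA_j$, where the $A_j\ge0$ are bounded operators on a Hilbert space containing $\mathcal U$. Equality was known for $d\le2$. The question for $d\ge3$ goes back to Bessmertnyĭ's thesis in the rational case; see [KV]. Theorem 2 follows from its solution.

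**Theorem 3.**

**(a)** *If $d\le3$, every $h\in\mathcal P_d(\mathcal U)$ has the form (3), with $V$ a bounded operator defined on $\mathcal U$. Hence $\mathcal P_d(\mathcal U)=\mathcal B_d(\mathcal U)$.*

**(b)** *If $d\ge4$, some rational $h\in\mathcal P_d$ with real coefficients is not in $\mathcal B_d(\mathbb C)$ and is not of the form (3).*

The preprint [Be] asserts that every rational function in $\mathcal P_d$ with real coefficients belongs to the Bessmertnyĭ class, for all $d$. Theorem 3(b) shows that this assertion is false for $d\ge4$.

## 2. Preliminaries

Let $h\in\mathcal P_d(\mathcal U)$ and $v\in\Pi^d$. The set of $\lambda\in\mathbb C$ with $\lambda v\in\Pi^d$ is a sector containing $(0,\infty)$, and $h(\lambda v)=\lambda h(v)$ there by the identity theorem. This formula therefore extends $h$ holomorphically to the connected open set
$$\Omega_d=\bigcup_{\lambda\ne0}\lambda\Pi^d .$$
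For $v\in(0,\infty)^d$ we have $\operatorname{Re}(\lambda h(v))\ge0$ for all $\lambda\in\Pi$. Hence $h(v)$ is self-adjoint and $h(v)\ge0$.

We use two known criteria.

* **Agler [Ag].** A holomorphic function $\varphi$ on $\Delta^n$ is Schur–Agler if and only if $1-\varphi(z)\overline{\varphi(y)}=\sum_j(1-z_j\bar y_j)K_j(z,y)$ for some positive semidefinite kernels $K_j$.

* **Kalyuzhnyĭ-Verbovetzkiĭ [KV, §2].** A function $h\in\mathcal P_d(\mathcal U)$ lies in $\mathcal B_d(\mathcal U)$ if and only if there are positive semidefinite kernels $K_j$ on $\Omega_d$, holomorphic in the first argument, with
$$h(v)=\sum_jv_jK_j(v,u)\qquad(u,v\in\Omega_d).\tag{4}$$

Interchanging $u$ and $v$ in (4) and taking adjoints gives
$$h(v)\pm h(u)^*=\sum_j(v_j\pm\bar u_j)K_j(v,u).\tag{5}$$

Formula (3) implies (4). Indeed, $L(v)=\sum Y_j/v_j$ has uniformly positive real part for each $v\in\Pi^d$, so it is invertible on $\Omega_d$. Take
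$$K_j(v,u)=(v_j\bar u_j)^{-1}\,V^*\,(L(u)^*)^{-1}\,Y_j\,L(v)^{-1}V .$$

We also use the classical half-plane form of the Julia–Wolff–Carathéodory theorem: for holomorphic $u:\Pi\to\Pi$,
$$\lim_{t\to+\infty}\frac{u(t)}t=\inf_{\lambda\in\Pi}\frac{\operatorname{Re}u(\lambda)}{\operatorname{Re}\lambda}\in[0,\infty).\tag{6}$$

## 3. Proof of Theorem 1

**(a)** For $j\le d$ put $\zeta_j=(x_j+z_j)/(x_j-z_j)$, so that $\operatorname{Re}\zeta_j=1/\rho_j$. Define $F:\Pi^d\times\Delta^{n-d}\to\Pi$ by
$$F(\zeta,z'')=\frac{\tau+f(z)}{\tau-f(z)}.$$
Then $\operatorname{Re}F=(1-|f|^2)/|\tau-f|^2$, and (2) reads $\operatorname{Re}F\ge\alpha^{-1}\min_j\operatorname{Re}\zeta_j$.

Let $F_t(\zeta,z'')=F(t\zeta,z'')/t$ for $t\ge1$. For $a\in(0,\infty)^d$, apply (6) to $\lambda\mapsto F(\lambda a,z'')$. It shows that $F_t(a,z'')$ converges to a real number which is at least $\alpha^{-1}\min_ja_j$.

The functions $F_t$ have positive real part and are bounded at one point, so they are locally uniformly bounded. They converge on the uniqueness set $(0,\infty)^d\times\Delta^{n-d}$. By Montel's theorem they converge locally uniformly to a holomorphic function $g$.

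For $a\in(0,\infty)^d$, the function $g(a,\cdot)$ is holomorphic and real, hence constant. Thus $g$ does not depend on $z''$. The identity $F_t(s\zeta,z'')=sF_{st}(\zeta,z'')$ gives homogeneity. Since $\operatorname{Re}g\ge0$ and $g(\mathbf 1)>0$, we have $g\in\mathcal P_d$. Set
$$h(v)=1/g(\mathbf 1/v).$$
Then $h\in\mathcal P_d$, and $h(a)\le\alpha\max_ja_j$ on $(0,\infty)^d$. With $t=2/s$,
$$\frac{\tau-f(x'(\mathbf 1-sv),z'')}{s}=\frac{\tau}{F_t(\mathbf 1/v-\mathbf 1/t,\ z'')+1/t}\longrightarrow\tau h(v)$$
locally uniformly. Taking $v=\mathbf 1$ and $z''=x''$, and using $1-|f|\le|\tau-f|$, we get $\alpha\le h(\mathbf 1)$. Hence $h(\mathbf 1)=\alpha$.

**(b)** Since $1-|z_j|^2\le2|w_j|$, we have $|w_j|\le2\rho_j$. So on $H(x,M)$,
$$\delta\le\operatorname{Re}w_j\le|w_j|\le2M^2\delta .$$
Thus $w/\delta$ stays in a compact subset of $\Pi^d$. By (a), the holomorphic functions
$$R_s(v,z'')=s^{-1}R(x'(\mathbf 1-sv),z'')$$
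tend to $0$ locally uniformly, and so do all their derivatives. Moreover $|\partial^\gamma R_s|=s^{|\gamma'|-1}|\partial^\gamma R|$ at corresponding points. Take $s=\delta$ and $v=w/\delta$.

**(c)** Write $\zeta=a+iy$ with $a,y$ real, and apply (6) to $u(\lambda)=F(\lambda a+iy,z'')$. Since $u(t)/t=F_t(a+iy/t,z'')\to g(a)$, we get $\operatorname{Re}F(\zeta,z'')\ge g(a)$. This is the first inequality. The second was proved in (a).

For minimality, fix $a\in(0,\infty)^d$ and take $\zeta=t\mathbf 1/a$, so that $\rho=a/t$. Any homogeneous majorant $\tilde h$ satisfies $\tilde h(a)\ge1/\operatorname{Re}F_t(\mathbf 1/a,z'')$, and the right side tends to $h(a)$.

**(d)** On $H(x,M)$, inequality (2) gives
$$1-|f|^2\le4\,\frac{1-|f|}{1+|f|}\le4\,\frac{|\tau-f|^2}{1-|f|^2}\le4\alpha M^2(1-\|z\|^2).$$
The Schwarz–Pick lemma gives $\sum_j|\partial_jf|\le(1-|f|^2)/(1-\|z\|^2)$, and the bound follows.

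Along the curve $z=(x'(\mathbf 1-sv),x'')$ with $v\in\Pi^d$, we have, as $s\downarrow0$,
$$\frac{1+\|z\|}{1-\|z\|}\max_j\rho_j\longrightarrow\frac{\max_j\big(|v_j|^2/\operatorname{Re}v_j\big)}{\min_j\operatorname{Re}v_j}.\tag{7}$$
For optimality, let $M^{-2}<\varepsilon<1$ and use (f) with $h(v)=(\varepsilon/v_1+(1-\varepsilon)/v_2)^{-1}$. Here $\alpha=1$. For $v=(\varepsilon,1,\dots,1)$ the limit in (7) is $1/\varepsilon<M^2$, while
$$\partial_1h(v)=\frac1{\varepsilon(2-\varepsilon)^2}\ge\frac1{4\varepsilon}.$$
Letting $\varepsilon\downarrow M^{-2}$ and using (b), we see that no general bound smaller than $\alpha M^2/4$ holds.

**(e)** By (7), each of the curves just used eventually lies in a Korányi region. Along it, $\partial_jf\to\tau\bar x_j\partial_jh(v)$ for $j\le d$. Together with (b), this shows that the first two conditions are equivalent.

Let $Q$ be the Hessian form of $h$ at $\mathbf 1$; it is real. By (b), the expression in the third condition tends to $-\tau\operatorname{tr}Q$. It remains to show that $\operatorname{tr}Q=0$ forces $h$ to be linear.

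For $y\in\mathbb R^d$, (6) gives $\operatorname{Re}h(\lambda\mathbf 1+iy)\ge\alpha\operatorname{Re}\lambda$ on $\Pi$. Consider
$$q(s)=\frac{h(\mathbf 1+isy)-\alpha-is\,\nabla h(\mathbf 1)\cdot y}{s}=-\tfrac12Q(y)\,s+O(s^2).$$
This function is holomorphic near $0$. Taking $\lambda=1/s$ shows that $\operatorname{Re}q(s)\ge0$ when $\operatorname{Re}s>0$. Its leading Taylor term then shows that either $q\equiv0$ or $q'(0)>0$. So $Q(y)\le0$, with equality only if $q\equiv0$.

If $\operatorname{tr}Q=0$, it follows that $Q=0$, and then all Taylor terms of $h$ at $\mathbf 1$ of order at least two vanish. Thus $h$ is affine, and by homogeneity it is linear.

**(f)** The function $f_h$ maps $\Delta^n$ into $\Delta$. At $z'=x'(\mathbf 1-sv)$ we have $c_j=sv_j/(2-sv_j)$, so
$$\frac{\tau-f_h}{s}=\frac{2\tau h(c)}{s(1+h(c))}\longrightarrow\tau h(v).$$
This gives (1) for $f_h$ and identifies its slope function. ∎

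## 4. A realization on the bidisk with controlled spectrum

The representation (8) below is due to Agler [Ag]. What we need in addition is invertibility at boundary points, and an arbitrary realization need not have this property. Realizations with such boundary regularity were known for rational inner functions [AMY2] and for quasi-rational inner functions [BPT].

We construct one in general from the Herglotz measure. The subspaces used are those of the Berger–Coburn–Lebow model of two commuting isometries [BCL]. Related orthogonal decompositions appear in [BSV] and [Kn].

**Proposition 4.** *Let $\Phi:\Delta^2\to L(\mathcal U)$ be holomorphic with $\operatorname{Re}\Phi\ge0$. Let $X\subset\mathbb T^2$ be open, and suppose that $\|\operatorname{Re}\Phi(r\eta)\|\to0$ as $r\uparrow1$, locally uniformly for $\eta\in X$.*

*Then there are a Hilbert space $E=E_1\oplus E_2$ with coordinate projections $P_1,P_2$, a unitary $W$ on $E$, and a bounded operator $e:\mathcal U\to E$ with the following properties. Writing $\zeta_P=\zeta_1P_1+\zeta_2P_2$, we have*
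$$\Phi(\zeta)+\Phi(0)^*=2e^*(I-W\zeta_P)^{-1}e\qquad(\zeta\in\Delta^2),\tag{8}$$
*and $I-W\omega_P$ is invertible for every $\omega\in X$.*

**Proof.** *Step 1: the measure.* Let $m$ be normalized Haar measure on $\mathbb T^2$. The positive maps
$$\Lambda_r(\phi)=\int_{\mathbb T^2}\phi(\bar\eta)\operatorname{Re}\Phi(r\eta)\,dm(\eta),\qquad\phi\in C(\mathbb T^2),$$
have norm at most $\|\operatorname{Re}\Phi(0)\|$. They converge on trigonometric polynomials as $r\uparrow1$. Hence they converge pointwise to a positive map $\Lambda:C(\mathbb T^2)\to L(\mathcal U)$.

By the Naimark–Stinespring dilation theorem, $\Lambda(\phi)=e^*\phi(a,b)e$. Here $a,b$ are commuting unitaries on a Hilbert space $\mathcal K$, the operator $e:\mathcal U\to\mathcal K$ is bounded, and the vectors $\psi(a,b)e\xi$, for $\psi\in C(\mathbb T^2)$ and $\xi\in\mathcal U$, span a dense subspace. Reading off the Fourier coefficients of $\operatorname{Re}\Phi$ gives
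$$e^*a^jb^{-k}e=0\qquad(j,k\ge1),\tag{9}$$
$$2e^*(I-\zeta_1a)^{-1}(I-\zeta_2b)^{-1}e=\Phi(\zeta)+\Phi(0)^*.\tag{10}$$

Fix $\omega\in X$. Choose a continuous $\phi\ge0$ with $\phi(\bar\omega)>0$ and with compact support in $\{\eta:\bar\eta\in X\}$. The hypothesis gives $\Lambda(|\phi\psi|^2)=0$ for every continuous $\psi$. Hence $\phi(a,b)$ vanishes on a dense subspace, and so $\phi(a,b)=0$.

The continuous function $|1-\omega_1\eta_1|^2+|1-\omega_2\eta_2|^2+\phi(\eta)$ is strictly positive on $\mathbb T^2$. Therefore there is $\kappa=\kappa(\omega)>0$ with
$$\|(I-\omega_1a)y\|^2+\|(I-\omega_2b)y\|^2\ge\kappa\|y\|^2\qquad(y\in\mathcal K).\tag{11}$$

*Step 2: the unitary.* Let $\mathcal L$ be the closed span of the spaces $a^jb^{-k}e\,\mathcal U$ with $j\ge0$ and $k\ge1$. Then
$$a\mathcal L\subset\mathcal L\subset b\mathcal L,\qquad a\mathcal L\subset ab\mathcal L\subset b\mathcal L .$$
Put
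$$E=b\mathcal L\ominus a\mathcal L,\qquad E_1=b\mathcal L\ominus\mathcal L,\qquad E_2=\mathcal L\ominus a\mathcal L .$$
The two chains give $E=E_1\oplus E_2=aE_1\oplus bE_2$. So
$$W(y_1+y_2)=ay_1+by_2\qquad(y_j\in E_j)$$
defines a unitary on $E$. We have $e\,\mathcal U\subset b\mathcal L$, and $e\,\mathcal U\perp a\mathcal L$ by (9). Thus $e\,\mathcal U\subset E$.

*Step 3: the formula.* Given $\xi\in\mathcal U$ and $\zeta\in\Delta^2$, let $y=y_1+y_2=(I-W\zeta_P)^{-1}e\xi$. This means
$$(I-\zeta_1a)y_1+(I-\zeta_2b)y_2=e\xi .$$
Apply $e^*(I-\zeta_1a)^{-1}(I-\zeta_2b)^{-1}$ and use (10):
$$e^*(I-\zeta_2b)^{-1}y_1+e^*(I-\zeta_1a)^{-1}y_2=\tfrac12(\Phi(\zeta)+\Phi(0)^*)\xi .$$
Let $k\ge1$. The vector $b^ky_1$ is orthogonal to $b^k\mathcal L$, which contains $b\mathcal L$ and hence $e\,\mathcal U$. The vector $a^ky_2$ lies in $a\mathcal L$, which is orthogonal to $e\,\mathcal U$. So only the constant terms of the two geometric series survive, and the left side equals $e^*y$. This proves (8).

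*Step 4: invertibility.* Let $\omega\in X$. Replacing $a,b$ by $\omega_1a,\omega_2b$ changes none of the subspaces and replaces $W$ by $W\omega_P$. So in this step we may assume that $\omega=(1,1)$.

The unitary $U=ab^{-1}$ maps $b\mathcal L$ onto its subspace $a\mathcal L$. Hence the spaces $U^kE$, $k\ge0$, are mutually orthogonal. Consequently
$$S_N=N^{-1/2}(I+U+\dots+U^{N-1})$$
is isometric on $E$. It commutes with $a$ and $b$, and
$$\|S_N(a-b)\|=N^{-1/2}\|(U^N-I)b\|\le2N^{-1/2}.$$

Let $y=y_1+y_2\in E$ and put $y^\circ=(I-W)y\in E$. Then
$$(I-a)y=y^\circ-(a-b)y_2,\qquad(I-b)y=y^\circ+(a-b)y_1 .$$
Apply $S_N$ to both identities, and use (11) for the vector $S_Ny$:
$$\kappa\|y\|^2\le2\big(\|y^\circ\|+2N^{-1/2}\|y\|\big)^2 .$$
Letting $N\to\infty$ shows that $I-W$ is bounded below. It is normal, so it is invertible. ∎

## 5. Three variables: proof of Theorem 3(a)

It suffices to treat $d=3$. For smaller $d$, add dummy variables and afterwards set them equal to $v_1$. Let $h\in\mathcal P_3(\mathcal U)$ and put
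$$G(t_1,t_2)=h\Big(\frac1{1+t_1},\frac1{1+t_2},1\Big),\qquad J=(-1,\infty).$$

For $t\in\mathbb H^2\cup J^2$, the three entries on the right have arguments in $(-\pi,0]$, so they form a point of $\Omega_3$. This point is a limit of points of $-i\Pi^3$, where $\operatorname{Im}h\le0$. Thus $G$ is holomorphic near $\mathbb H^2\cup J^2$, with $\operatorname{Im}G\le0$ on $\mathbb H^2$ and $G\ge0$ on $J^2$.

The substitution $\zeta_j=(1+it_j)/(1-it_j)$ maps $\mathbb H^2$ onto $\Delta^2$. It maps $J^2$ onto an open set $X\subset\mathbb T^2$ containing $(1,1)$. Proposition 4 applies to $\Phi(\zeta)=iG(t)$ and $X$. By continuity, (8) also holds on $X$.

Since $I-W$ is invertible, we can define bounded operators
$$B=-i(I+W)(I-W)^{-1}=B^*,\qquad\beta=2(I-W)^{-1}e .$$
For $t\in J^2$ put $T=t_1P_1+t_2P_2$. Then $\zeta_P=(I+iT)(I-iT)^{-1}$, and
$$I-W\zeta_P=(I-W)(I+BT)(I-iT)^{-1}.\tag{12}$$
Hence $I+BT$ is invertible. Taking $t_1=t_2=s$ shows that $I+sB$ is invertible for every $s>-1$. Therefore
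$$0\le B\le I .$$

From (12) and the identity $B+iI=2i(I-W^*)^{-1}$ we get
$$(I-W\zeta_P)^{-1}-(I-W)^{-1}=-2i\,(I-W^*)^{-1}\,T(I+BT)^{-1}(I-W)^{-1}.$$
Subtract (8) at $(1,1)$ from (8) at $\zeta$. With $C=G(0,0)$, the result is
$$G(t)=C-\beta^*T(I+BT)^{-1}\beta\qquad(t\in J^2).\tag{13}$$

Take $t_1=t_2=1/\varepsilon$ with $\varepsilon>0$. Since $G\ge0$, we get $\beta^*(B+\varepsilon I)^{-1}\beta\le C$. So the operators $(B+\varepsilon I)^{-1/2}\beta$ are uniformly bounded. Let $V_0$ be a weak operator cluster point of them as $\varepsilon\downarrow0$. Then $V_0^*V_0\le C$. Also $B^{1/2}V_0=\beta$, because $(B+\varepsilon I)^{1/2}\to B^{1/2}$ in norm.

Substitute $\beta=B^{1/2}V_0$ in (13), and use
$$I-B^{1/2}T(I+BT)^{-1}B^{1/2}=(I+B^{1/2}TB^{1/2})^{-1}.$$
This gives
$$G(t)=(C-V_0^*V_0)+V_0^*(I+B^{1/2}TB^{1/2})^{-1}V_0 .\tag{14}$$

On $E\oplus\mathcal U$ define
$$Y_1=B^{1/2}P_1B^{1/2}\oplus0,\qquad Y_2=B^{1/2}P_2B^{1/2}\oplus0,\qquad Y_3=(I-B)\oplus I,$$
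and let $V\xi=V_0\xi\oplus(C-V_0^*V_0)^{1/2}\xi$. The $Y_j$ are positive semidefinite and sum to $I$. Formula (14) becomes
$$G(t)=V^*\big((1+t_1)Y_1+(1+t_2)Y_2+Y_3\big)^{-1}V .$$
This is (3) at the points $(v_1,v_2,1)$ with $v_1,v_2>0$. Homogeneity extends it to $(0,\infty)^3$, and the identity theorem extends it to $\Pi^3$. By Section 2, $h\in\mathcal B_3(\mathcal U)$. ∎

For scalar rational $h$, closely related finite-dimensional representations come from interlacers of hyperbolic plane curves [KNP].

## 6. Four variables: proof of Theorem 3(b)

We construct a function in $\mathcal P_4$ with a three-variable slice that violates von Neumann's inequality. The following lemma is a variant of a homogenization theorem of Borcea, Brändén and Liggett [BBL].

**Lemma 5.** *Let $S$ be a real polynomial of degree $\nu$ in $m$ variables with no zeros in $\mathbb H^m\cup(0,\infty)^m$. Then $\widehat S(y,y_0)=y_0^\nu S(y/y_0)$ has no zeros in $\mathbb H^{m+1}$.*

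**Proof.** We use Gårding's theorem [Gå]. Suppose that a real homogeneous polynomial $A$ and a real vector $u$ satisfy $A(u)\ne0$, and that $t\mapsto A(y+tu)$ has only real zeros for every real $y$. Then the same holds with $u$ replaced by any point in the connected component of the real set $\{A\ne0\}$ that contains $u$.

The nonzero polynomial $\widehat S(y,0)=\lim_{s\to+\infty}s^{-\nu}S(sy)$ has no zeros in $\mathbb H^m$, by Hurwitz's theorem. By homogeneity it has none in $-\mathbb H^m$ or in $(0,\infty)^m$. Since $S$ is real, $S$ also has no zeros in $-\mathbb H^m$.

It follows that $\widehat S(y+t\mathbf 1,y_0)\ne0$ whenever $(y,y_0)$ is real and $t$ is not real. Moreover, $\widehat S$ has no zeros on the connected set $(0,\infty)^m\times[0,\infty)$, which contains $(\mathbf 1,0)$. Gårding's theorem now gives $\widehat S(y+iu)\ne0$ for all $y\in\mathbb R^{m+1}$ and $u\in(0,\infty)^{m+1}$. ∎

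*Step 1: an inner function that is not Schur–Agler.* Let $a_{jj}=1$ and $a_{jk}=-1$ for $j\ne k$. The Kaijser–Varopoulos polynomial
$$p(\zeta)=\sum_{j,k=1}^3a_{jk}\zeta_j\zeta_k$$
has supremum $5$ in modulus on $\Delta^3$ [Va]. On a space with orthonormal basis $e_0,\dots,e_4$, define
$$T_je_0=e_j,\qquad T_je_k=a_{jk}e_4/\sqrt3,\qquad T_je_4=0\qquad(1\le j,k\le3).$$
These are commuting contractions. Every product of three of them is zero, and $p(T)e_0=3\sqrt3\,e_4$.

Let $r=10/51$, so that $5r<1<3\sqrt3\,r$. Following Rudin's construction of inner functions [Ru, Chapter 5], put
$$\varphi(\zeta)=\frac{(\zeta_1\zeta_2\zeta_3)^2+r\,p(\zeta)}{1+r\,(\zeta_1\zeta_2\zeta_3)^2\,p(\mathbf 1/\zeta)} .$$
The denominator is a polynomial. It has no zeros on the closed tridisk, because $5r<1$. We have $|\varphi|=1$ on $\mathbb T^3$, $\varphi(\mathbf 1)=1$, and $\varphi(\Delta^3)\subset\Delta$.

The Taylor series of $\varphi-rp$ has no terms of degree less than three. Hence $\varphi(sT)=rs^2p(T)$, which has norm greater than $1$ for $s<1$ close to $1$. Thus $\varphi$ is not Schur–Agler.

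*Step 2: homogenization.* Choose an open arc $\Gamma\subset\mathbb T$ containing $1$ such that $\operatorname{Re}\varphi>0$ on $\Gamma^3$. Choose a Möbius map $\psi$ of $\mathbb H$ onto $\Delta$ with $\psi((0,\infty))\subset\Gamma$. The map $\chi(\omega)=(\omega+i)/(1+i\omega)$ sends $\Delta$ onto $\mathbb H$ and the open right half of $\mathbb T$ onto $(0,\infty)$. Put
$$k(y_1,y_2,y_3)=\chi\big(\varphi(\psi(y_1),\psi(y_2),\psi(y_3))\big).$$

This rational function is holomorphic near $\mathbb H^3\cup(0,\infty)^3$. It maps $\mathbb H^3$ into $\mathbb H$ and is positive on $(0,\infty)^3$. So $k=k_1/k_0$ with coprime real polynomials $k_0,k_1$. A rational function in lowest terms is unbounded near every zero of its denominator. Hence $k_0$ has no zeros in $\mathbb H^3\cup(0,\infty)^3$.

The polynomial $S(y,\sigma)=k_1(y)+\sigma k_0(y)$ therefore has no zeros in $\mathbb H^4\cup(0,\infty)^4$. Let $\nu$ be its degree. By Lemma 5, the polynomial
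$$\widehat S=\widehat k_1(y,y_0)+\sigma\,\widehat k_0(y,y_0),\qquad\widehat k_1=y_0^\nu k_1(y/y_0),\quad\widehat k_0=y_0^{\nu-1}k_0(y/y_0),$$
has no zeros in $\mathbb H^5$. Divide by $\sigma$ and let $\sigma\to i\infty$. Hurwitz's theorem shows that $\widehat k_0$ has no zeros in $\mathbb H^4$. Thus
$$h(y,y_0)=\widehat k_1/\widehat k_0=y_0\,k(y/y_0)$$
is holomorphic on $\mathbb H^4$, and $h+\sigma\ne0$ there for all $\sigma\in\mathbb H$. This means that $\operatorname{Im}h\ge0$ on $\mathbb H^4$.

By homogeneity, $\operatorname{Re}h\ge0$ on $\Pi^4$. Since $h(\mathbf 1)>0$, we conclude that $h\in\mathcal P_4$.

*Step 3: there is no realization.* Suppose that $h$ satisfies (4). Use (5) with the minus sign at the points $(y,1),(u,1)\in\Omega_4$, where $y,u\in\mathbb H^3$. The fourth term vanishes, leaving
$$k(y)-\overline{k(u)}=\sum_{j=1}^3(y_j-\bar u_j)\,K_j\big((y,1),(u,1)\big).$$
Every Möbius map $\mu$ of $\Delta$ onto $\mathbb H$ satisfies
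$$\mu(\zeta)-\overline{\mu(\eta)}=i\,\ell(\zeta)\overline{\ell(\eta)}\,(1-\zeta\bar\eta)$$
for some zero-free holomorphic function $\ell$ on $\Delta$. Applying this to $\chi$ and to $\psi^{-1}$ gives
$$1-\varphi(\zeta)\overline{\varphi(\eta)}=\sum_{j=1}^3(1-\zeta_j\bar\eta_j)\,\widetilde K_j(\zeta,\eta)$$
with positive semidefinite kernels $\widetilde K_j$. So $\varphi$ is Schur–Agler, contradicting Step 1.

Hence $h$ does not satisfy (4). By Section 2, it is neither in $\mathcal B_4(\mathbb C)$ nor of the form (3).

For $d>4$, regard $h$ as a function of $d$ variables that depends only on the first four. A decomposition (4), restricted to $v_4=\dots=v_d$, would give one in four variables, which is impossible. ∎

## 7. Proof of Theorem 2

**(a)** The slope function $h$ lies in $\mathcal P_d$ by Theorem 1(a). So it has the form (3) by Theorem 3(a).

It therefore satisfies (5) with the plus sign. Under Cayley transforms in the variables and in the value, this identity becomes an Agler decomposition of $f^\sharp=f_h$. Thus $f^\sharp$ is Schur–Agler.

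By Theorem 1(f), $f$ and $f^\sharp$ have the same boundary value $\tau$ and the same slope function. Theorem 1(b) gives $f-f^\sharp=o(\delta)$ in every Korányi region.

**(b)** Let $h$ be given by Theorem 3(b), and let $f=f_h$. The function $h$ is rational, has real coefficients and is homogeneous of degree one. So it is purely imaginary almost everywhere on $(i\mathbb R)^d$, and $f$ is a rational inner function. By Theorem 1(f), $f$ satisfies (1) and has slope function $h$, which is not of the form (3).

Suppose that a Schur–Agler function $f^\sharp$ satisfies $f-f^\sharp=o(\delta)$ in every Korányi region. Its slice $z'\mapsto f^\sharp(z',x'')$ is Schur–Agler on $\Delta^d$. By (7), this slice satisfies Julia's condition at $x'\in\mathbb T^d$ and has slope function $h$. The theorem of [AELY] stated in Section 1 then gives (3) for $h$, a contradiction. ∎

## References

[Ab] M. Abate, *The Julia–Wolff–Carathéodory theorem in polydisks*, J. Anal. Math. 74 (1998), 275–306.

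[Ag] J. Agler, *On the representation of certain holomorphic functions defined on a polydisc*, Oper. Theory Adv. Appl. 48 (1990), 47–66.

[AELY] J. Agler, C. Evans, Z. Lykova, N. J. Young, *Boundary behavior of functions in the Schur–Agler class of the polydisc*, arXiv:2508.13742, version of July 2026.

[AMY1] J. Agler, J. E. McCarthy, N. J. Young, *A Carathéodory theorem for the bidisk via Hilbert space methods*, Math. Ann. 352 (2012), 581–624.

[AMY2] J. Agler, J. E. McCarthy, N. J. Young, *Operator monotone functions and Löwner functions of several variables*, Ann. of Math. 176 (2012), 1783–1826.

[ATY] J. Agler, R. Tully-Doyle, N. J. Young, *Boundary behavior of analytic functions of two variables via generalized models*, arXiv:1203.6589.

[AF] L. Arosio, M. Fiacchi, *The Julia–Wolff–Carathéodory theorem in convex finite type domains*, arXiv:2407.09199.

[BSV] J. A. Ball, C. Sadosky, V. Vinnikov, *Scattering systems with several evolutions and multidimensional input/state/output systems*, Integral Equations Operator Theory 52 (2005), 323–393.

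[BCL] C. A. Berger, L. A. Coburn, A. Lebow, *Representation and index theory for C\*-algebras generated by commuting isometries*, J. Funct. Anal. 27 (1978), 51–99.

[Be] M. F. Bessmertnyĭ, *Representation of rational positive real functions of several variables by means of positive long resolvent*, arXiv:2103.02541.

[BPT] K. Bickel, J. E. Pascoe, R. Tully-Doyle, *Analytic continuation of concrete realizations and the McCarthy Champagne conjecture*, arXiv:2009.14188.

[BBL] J. Borcea, P. Brändén, T. M. Liggett, *Negative dependence and the geometry of polynomials*, J. Amer. Math. Soc. 22 (2009), 521–567.

[Gå] L. Gårding, *An inequality for hyperbolic polynomials*, J. Math. Mech. 8 (1959), 957–965.

[KV] D. S. Kalyuzhnyĭ-Verbovetzkiĭ, *On the Bessmertnyĭ class of homogeneous positive holomorphic functions of several variables*, arXiv:math/0301107.

[Kn] G. Knese, *Bernstein–Szegő measures on the two dimensional torus*, arXiv:math/0702203.

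[KNP] M. Kummer, S. Naldi, D. Plaumann, *Spectrahedral representations of plane hyperbolic curves*, Pacific J. Math. 303 (2019), 243–263.

[MP] J. E. McCarthy, J. E. Pascoe, *The Julia–Carathéodory theorem on the bidisk revisited*, arXiv:1610.01962.

[Ru] W. Rudin, *Function Theory in Polydiscs*, Benjamin, New York, 1969.

[Va] N. Th. Varopoulos, *On an inequality of von Neumann and an application of the metric theory of tensor products to operators theory*, J. Funct. Anal. 16 (1974), 83–100, with an addendum by S. Kaijser and N. Th. Varopoulos.
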